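\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\detp}{{\det}'}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The discrete Laplacian on a lattice polyhedron]
{The determinant of the discrete Laplacian on a lattice polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P\subset\RR^d$ be a Lipschitz lattice polyhedron, convex or not, and
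let $L_N$ be the Laplacian of a periodic weighted graph on the dilate $NP$,
with wired or free boundary. We show that, in every dimension, the logarithm
of the determinant of $L_N$ is a polynomial in $N$ plus
$-2\zeta(0)\log N-\zeta'(0)+o(1)$, where $\zeta$ is the zeta function of the
continuum Laplacian on $P$. The constant term of the polynomial is a sum of
contributions from the vertex cones. For $d\ge3$ such a formula was known
for tori and rectangular boxes. The free case requires a connectivity
condition at the boundary. We verify it for convex polytopes, which gives
the asymptotic number of their spanning trees, and we show by an example in
$\ZZ^3$ that it cannot be dropped.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:1}

This article is about an old question in spectral theory: how is the
determinant of the Laplace operator related to the determinants of its
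finite difference approximations? If $\lambda_1\le\lambda_2\le\cdots$ are
the eigenvalues of the Laplacian on a bounded domain, the function
\begin{equation}\label{eq:zeta}
\zeta(z)=\sum_{\lambda_k>0}\lambda_k^{-z}
\end{equation}
can in good cases be continued to $z=0$, and one defines the determinant to
be $e^{-\zeta'(0)}$. On a grid of mesh $1/N$ the Laplacian is a matrix. Its
determinant counts spanning trees and gives the partition function of the
Gaussian free field. The logarithm of this determinant has size $N^d$, so
in order to see $\zeta'(0)$ one has to find an expansion which is accurate
to within $o(1)$.

In the plane the form of this expansion, with a logarithmic term produced
by the corners, was predicted by Cardy and Peschel \cite{CP}. It was
obtained for rectangles by Duplantier and David \cite{DD}. Kenyon
\cite{Ke} studied simply connected rectilinear polygons, and asked for the
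relation with the zeta function. His question was answered in the work of
Finski \cite{Fi}, Izyurov--Khristoforov \cite{IK} and Greenblatt \cite{Gr}.

\medskip
The same question makes sense in every dimension (see for instance
\cite{Ve}). For $d\ge3$ it has been answered for flat tori \cite{CJK,Ve}
and for rectangular boxes \cite{Lo,HK}, where the eigenvalues can be written
down. To our knowledge it has remained open for general polyhedra. Here
there are contributions of order $N^{d-1},\dots,N$ from boundary layers
along faces, which may lie obliquely to the lattice, and these have to be
known with an absolute error $o(1)$. We will settle the question for
Lipschitz lattice polyhedra of any dimension, and for arbitrary periodic
graphs.

\medskip
To be specific, by a \emph{polyhedron} we mean a bounded connected open set
$P\subset\RR^d$ which near each boundary point is the region above a
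Lipschitz graph, and whose closure has a triangulation with vertices in
$\ZZ^d$. For $p\in\RR^d$ the \emph{tangent cone} $C_p$ is the cone such
that $P$ agrees with $p+C_p$ near $p$. We call $p$ a \emph{corner} if $C_p$
is not invariant under any non-zero lattice translation. The corners are
among the vertices of the triangulation, and so are lattice points.

Let $G=(V,E)$ be a connected, locally finite graph on which $\ZZ^d$ acts
freely, $v\mapsto v+n$, with a finite number $m$ of orbits of vertices. Fix
invariant weights $w_e>0$ on the edges, and a map $x:V\to\RR^d$ with
$x(v+n)=x(v)+n$. We say that $v$ lies in a subset of $\RR^d$ if $x(v)$
does. Orient the edges periodically, and put $df(e)=f(v')-f(v)$ if $e$ goes
from $v$ to $v'$. There are several reasonable ways to cut a piece of a
given shape out of $G$, and we treat them together.

\begin{definition}\label{def:rule}
A \emph{rule} assigns to each open set $S\subset\RR^d$ a set
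$V(S)\subset V$, in such a way that $V(S+n)=V(S)+n$ and the following holds
for some $r>0$. Whether $v\in V(S)$ depends only on $S\cap B(x(v),r)$; it
is so if this ball is contained in $S$, and it is not so if the ball misses
$S$.

The rule is \emph{anchored on $P$} if for each $D$ there is a $D'$ such
that, for all large integers $N$, every $v\in V(NP)$ is joined by a path in
$V(NP)$ with at most $D'$ edges to a vertex $v'$ with
$B(x(v'),D)\subset NP$.
\end{definition}

The simplest rule keeps the vertices which lie in $S$. For $G=\ZZ^d$,
another keeps the vertices of all the unit lattice cubes which meet $S$.
This one is anchored on every polyhedron, and it has an analogue for every
$G$ (see \S\ref{sec:4}).

Let $L_N$ be the operator on $\ell^2(V(NP))$ with quadratic form
$\sum w_e\,df(e)^2$. In the \emph{wired} case $f$ is extended by zero and
the sum is over all edges of $G$. In the \emph{free} case it is over the
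edges with both ends in $V(NP)$. We write $\detp L_N$ for the product of
the non-zero eigenvalues.

The corresponding continuum operator involves the quadratic form
\begin{equation}\label{eq:A}
A(\xi)=\frac1m\,\min_\chi\sum_{e\in E/\ZZ^d}
   w_e\bigl(\xi\cdot dx(e)+d\chi(e)\bigr)^2 ,
\end{equation}
where $\chi$ runs over the periodic functions on $V$. It is positive
definite because $G$ is connected, and for $\ZZ^d$ with unit weights it is
$|\xi|^2$. Let $\Delta$ be the operator on $L^2(P)$ defined by the form
$\int_PA(\nabla u)$, with domain $H^1_0(P)$ in the wired case and $H^1(P)$
in the free case. From now on $\lambda_k$ and $\zeta$ refer to $\Delta$.
Our main result is this.

\begin{theorem}\label{th:main}
Fix $G$, a rule and one of the two boundary conditions. There is a real
function $\kappa$ on the set of cones with the following property. Let $P$
be a polyhedron, and in the free case suppose that the rule is anchored on
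$P$. Then $\zeta$ continues analytically to $z=0$, and there are constants
$c_1,\dots,c_d$ such that, as the integer $N$ tends to infinity,
\begin{equation}\label{eq:main}
\log\detp L_N=\sum_{j=1}^dc_jN^j-2\zeta(0)\log N-\zeta'(0)
   +\sum_{p}\kappa(C_p)+O(N^{-1/10}),
\end{equation}
the last sum being over the corners of $P$.
\end{theorem}

Thus the coefficient of $\log N$ sees the graph only through $A$, and does
not see the rule at all. By the matrix-tree theorem, the wired determinant
is the weighted number of spanning trees of the graph obtained from $G$ by
collapsing the complement of $V(NP)$ to a point. For ordinary spanning trees
we will deduce a second theorem. Write $\tau(\Gamma)$ for the sum, over the
spanning trees of $\Gamma$, of the product of the weights of their edges.

\begin{theorem}\label{th:trees}
For each $G$ there is a function $\kappa$ on cones with the following
property. Let $\overline P$ be a $d$-dimensional convex lattice polytope,
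and let $\Gamma_N$ be the largest component of the subgraph induced on the
vertices lying in $N\overline P$. Then, for suitable constants $c_j$,
\begin{multline}\label{eq:trees}
\log\tau(\Gamma_N)=\sum_{j=1}^dc_jN^j-\bigl(2\zeta(0)+d\bigr)\log N\\
   -\zeta'(0)-\log(m\Vol P)+\sum_p\kappa(C_p)+O(N^{-1/10}),
\end{multline}
where $\zeta$ is the zeta function of the free (Neumann) problem on $P$.
\end{theorem}

The article is arranged as follows. In \S\ref{sec:2} we show that the sum
over $\ZZ^d$ of any local function of $NP$ is eventually a polynomial in
$N$. In \S\ref{sec:3} we deduce that the heat trace of $L_N$ is very nearly
a polynomial in $N$ for times a little smaller than $N^2$. In
\S\ref{sec:4} we compare it with the heat trace of $\Delta$, on a range of
times which begins a little below $N^2$. In \S\ref{sec:5} we use the overlap
of the two ranges to control the coefficients of the polynomial, and prove
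Theorem~\ref{th:main}. Earlier work is discussed in \S\ref{sec:6}. In
\S\ref{sec:7} we prove Theorem~\ref{th:trees} and show that it fails for a
non-convex polyhedron in $\RR^3$.

Because of this overlap, no analysis of discrete heat kernels on wedges or
cones will be needed. The letters $C$ and $c$ stand for positive constants
which may depend on $G$, $P$ and the rule.

\section{Lattice sums}
\label{sec:2}

\begin{definition}
A \emph{local weight of range $R\ge1$} is a real function $\rho$ on the open
subsets of $\RR^d$ such that $\rho(\emptyset)=0$ and $\rho(S)$ depends only
on $S\cap B(0,R)$. For $n\in\ZZ^d$ we put $\rho_S(n)=\rho(S-n)$.
\end{definition}

\begin{proposition}\label{prop:poly}
There is a constant $C_0\ge1$, depending only on $P$, such that for every
local weight $\rho$ of range $R$ there is a polynomial $\Pi_\rho$ with
\[
\sum_{n\in\ZZ^d}\rho_{NP}(n)=\Pi_\rho(N)\qquad\text{for }N\ge C_0R .
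\]
Its constant term has the form $\sum_p\epsilon_\rho(C_p)$, summed over the
corners, where $\epsilon_\rho(C_p)$ depends only on $\rho$ and the cone. If
$|\rho|\le m$, then $\Pi_\rho$ has degree at most $d$, and the coefficient
of $N^j$ is bounded by $CR^{d-j}$.
\end{proposition}

We adapt the usual proof of Brion's formula \cite{Br}, for which see
\cite{BP,BR}. Choose affine functions $h_i$ with integer coefficients whose
zero sets are the hyperplanes spanned by the facets of the $d$-simplices in
a triangulation of $\overline P$. A \emph{cell} is a non-empty set obtained
by prescribing the sign, $+$, $-$ or $0$, of every $h_i$. The set $P$ is a
union of bounded cells. For cells $\sigma$ and $\tau$, let $\sigma\tau$ be
the cell containing $p+\varepsilon(q-p)$, where $p\in\sigma$, $q\in\tau$ and
$\varepsilon>0$ is small. Its signs are those of $\sigma$ where these are
non-zero, and those of $\tau$ elsewhere. This product is therefore
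associative. Let $K_\sigma$ be the union of the cells $\tau$ with
$\sigma\tau\subset P$. Then $K_\sigma=p+C_p$ for every $p\in\sigma$, and
$K_\sigma$ is empty if $\sigma$ is unbounded.

\begin{lemma}\label{lem:BG}
If $C_0$ is large enough and $N\ge C_0R$, then
\begin{equation}\label{eq:BG}
\rho_{NP}=\sum_\sigma(-1)^{\dim\sigma}\rho_{NK_\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
The Brianchon--Gram identity \cite{BR} says that the indicator function of
a closed convex polytope is the sum, over its non-empty faces $\sigma$, of
$(-1)^{\dim\sigma}$ times the indicator function of its closed tangent cone
along $\sigma$. Apply it to the closure of a bounded cell $\omega$, at the
point $q+\varepsilon(q-o)$, where $q\in\tau$, $o\in\omega$ and
$\varepsilon>0$ is small. This point belongs to the closed tangent cone
along $\sigma$ exactly when $q$ is in the relative interior of that cone,
that is, when $\sigma\tau=\omega$. Hence
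\begin{equation}\label{eq:cells}
\sum_{\sigma:\ \sigma\tau=\omega}(-1)^{\dim\sigma}=
\begin{cases}1&\text{if }\tau=\omega,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Next, there is an $\varepsilon_0>0$ such that the closures of the cells
meeting any ball of radius at most $\varepsilon_0$ have a common point.
Indeed, there are only finitely many families of cells, and a finite system
of non-strict linear inequalities which can be satisfied up to arbitrarily
small errors has a solution, by Farkas' lemma.

Take $C_0\ge1/\varepsilon_0$, fix $n$, and let $B=B(n/N,R/N)$. Let $\tau$ be
the cell of such a common point. Then $\tau\tau'=\tau'$ for every cell
$\tau'$ meeting $B$. Consequently $K_\tau\cap B=P\cap B$ and
$K_{\sigma\tau}\cap B=K_\sigma\cap B$. If we put
$\Phi(\omega)=\rho_{NK_\omega}(n)$, the value of (\ref{eq:BG}) at $n$
becomes
\[
\Phi(\tau)=\sum_\sigma(-1)^{\dim\sigma}\Phi(\sigma\tau).
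\]
This follows from (\ref{eq:cells}), since $\Phi$ vanishes on unbounded
cells.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
Call a function $f$ on $\ZZ^d$ \emph{rational} if the formal series
$\sum f(n)z^n$, multiplied by some non-zero Laurent polynomial $b$, is a
Laurent polynomial $a$. In this case put $\calS f=a/b$. The map $\calS$ is
well defined and linear, and translation of $f$ by $k$ multiplies $\calS f$
by $z^k$. If $f$ is invariant under a translation $k\ne0$, then $f$ is
rational and $\calS f=0$: take $b=1-z^k$. We use the standard fact that the
indicator function of the lattice points of a rational convex polyhedron is
rational \cite{BP}.

Let $p$ be a corner. The value $\rho_{p+C_p}(n)$ depends only on the
integers $h_i(n)$, truncated to a fixed large interval. So $\rho_{C_p}$ is
a finite combination of such indicator functions, and is rational. If a
cell $\sigma$ is not a corner, then $K_\sigma$ is invariant under a non-zero
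lattice translation. Applying $\calS$ to (\ref{eq:BG}) therefore gives
\[
\sum_n\rho_{NP}(n)\,z^n=\sum_pz^{Np}\,\calS\rho_{C_p}(z).
\]
Fix once and for all a vector $\xi\in\RR^d$ with rationally independent
coordinates, and substitute $z_i=e^{s\xi_i}$. A non-zero Laurent polynomial
becomes a non-zero entire function of $s$, so $\calS\rho_{C_p}$ becomes a
meromorphic function $F_p(s)$. The sum we want is the constant term at
$s=0$ of $\sum_pe^{sNp\cdot\xi}F_p(s)$. This is a polynomial in $N$, and its
value at $N=0$ is the sum of the constant terms $\epsilon_\rho(C_p)$ of the
$F_p$.

If $|\rho|\le m$, then $|\Pi_\rho(N)|\le CN^d$ for $N\ge C_0R$. This bounds
the degree. Lagrange interpolation at the first $d+1$ multiples of
$\lceil C_0R\rceil$ bounds the coefficients.
\end{proof}

\section{The heat trace}
\label{sec:3}

Put
\[
Z_N(t)=\Tr e^{-tL_N},\qquad Z(s)=\Tr e^{-s\Delta}.
\]
Let $[P]=\sum_p[C_p]$ be the formal sum of the corner cones of $P$, an
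element of the real vector space which has the cones as a basis.

\begin{proposition}\label{prop:short}
There are continuous functions $\alpha_0,\dots,\alpha_d$ on $[0,\infty)$,
with $\alpha_j(t)=\alpha_j(0)+O(t)$ near zero, such that for every integer
$a\ge d$, all large $N$ and all $t\ge0$,
\begin{equation}\label{eq:short}
\Bigl|Z_N(t)-\sum_{j=0}^d\alpha_j(t)N^j\Bigr|\le C_aN^{d-2a}(t+t^a).
\end{equation}
Every linear relation among elements $[P]$ also holds among the
corresponding functions $\alpha_0$.
\end{proposition}

\begin{proof}
We use Carne's device of expanding in Chebyshev polynomials \cite{Ca}. For
an open set $S$, define $L_S$ on $\ell^2(V(S))$ in the same way as $L_N$.
Let $\Lambda$ be the largest total weight of the edges at a vertex of $G$.
Then $M_S=1-L_S/\Lambda$ has spectrum in $[-1,1]$. Write
\[
e^{-\Lambda t(1-\cos\theta)}=\sum_{k\in\ZZ}q_k(t)e^{ik\theta}.
\]
The $q_k(t)$ are the transition probabilities of a continuous time simple
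random walk on $\ZZ$. Differentiating at $\theta=0$ we get
\begin{equation}\label{eq:moments}
\sum_kq_k(t)\,k^{2a}\le C_a(t+t^a).
\end{equation}
If $T_k$ is the polynomial with $T_k(\cos\theta)=\cos k\theta$, then
\[
e^{-tL_S}=\sum_{k\in\ZZ}q_k(t)\,T_{|k|}(M_S),\qquad \|T_k(M_S)\|\le1 .
\]

Let $F\subset V$ be a set of representatives for the orbits. For $k\ge0$
put
\[
\rho^k(S)=\sum_{v\in F\cap V(S)}T_k(M_S)(v,v).
\]
This is a local weight of range $C(k+1)$, it is bounded by $m$, and
$\sum_n\rho^k_{NP}(n)=\Tr T_k(M_{NP})$. By Proposition~\ref{prop:poly},
\[
\Tr T_k(M_{NP})=\sum_{j=0}^db_{kj}N^j\quad\text{for }N\ge C_1(k+1),
\qquad |b_{kj}|\le C(k+1)^{d-j}.
\]
Suppose $N\ge2C_1$. For the remaining values of $k$ we have $k\ge N/2C_1$,
and both sides of this equation are $O(k^d)=O(N^{d-2a}k^{2a})$. Define
$\alpha_j(t)=\sum_kq_k(t)\,b_{|k|j}$. The estimate (\ref{eq:short}), the
continuity and the behavior at zero follow from (\ref{eq:moments}). The
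last assertion holds because $b_{k0}=\sum_p\epsilon_{\rho^k}(C_p)$ is a
linear function of $[P]$.
\end{proof}

\section{Homogenization}
\label{sec:4}

In this section we compare the eigenvalues $\mu_1\le\mu_2\le\cdots$ of
$N^2L_N$ with the $\lambda_k$. The methods are the classical ones of
periodic homogenization; all that we need is a rate of convergence which is
some power of $N$. We use two standard facts about bounded Lipschitz
domains: the Weyl bounds
\begin{equation}\label{eq:weyl}
ck^{2/d}\le1+\lambda_k\le Ck^{2/d},
\end{equation}
and the boundary layer inequality
\begin{equation}\label{eq:layer}
\int_{\{y\in P:\ \dist(y,\partial P)<\varepsilon\}}u^2
   \le C\varepsilon\,\|u\|^2_{H^1(P)} .
\end{equation}

\begin{lemma}\label{lem:field}
There is a smooth compactly supported vector field $X$ on $\RR^d$ such that
$B(y+sX(y),cs)\subset P$ for all $y\in\overline P$ and all small $s>0$.
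\end{lemma}

\begin{proof}
By the Lipschitz condition we can cover $\overline P$ by finitely many balls
$U_i$, and choose vectors $X_i$, so that $y+s(X_i+\xi)\in P$ whenever
$y\in\overline P$, $s>0$, $|\xi|<c$ and both points are in $U_i$. Let
$\chi_i$ be a subordinate partition of unity and $X=\sum\chi_iX_i$. We pass
from $y$ to $y+s(X(y)+\xi)$ by adding the vectors $s\chi_i(y)(X_i+\xi)$ one
at a time. For small $s$, each step with $\chi_i(y)>0$ ends in $P$.
\end{proof}

This gives the anchored rules mentioned in \S\ref{sec:1}. Let $Q=[0,1]^d$.
Take a finite connected set $W\subset V$ which meets every orbit, and meets
its translates by the standard basis vectors. Let $V(S)$ be the union of the
sets $W+n$ for which $n+Q$ meets $S$. Any point $y\in NP$ is joined to a
point at depth greater than $D$ by a segment in $NP$ of bounded length, in
the direction $X(y/N)$. The cubes which meet this segment supply the required
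path.

\medskip
For an open set $U\subset\RR^d$, a function $u$ on $\RR^d$ and a function
$f$ on $V$, put
\begin{align*}
\|u\|_U^2&=\int_Uu^2, & \En_U(u)&=\int_UA(\nabla u),\\
\|f\|_U^2&=\frac1m\sum f(v)^2, & \En_U(f)&=\frac1m\sum w_e\,df(e)^2 .
\end{align*}
The sums are over the vertices lying in $U$ and the edges with both ends
lying in $U$. Let $\ell_0$ be a large constant. For $\ell\ge\ell_0$ write
$U'=U+B(0,5\ell)$.

\begin{lemma}\label{lem:transfer}
For each $\ell\ge\ell_0$ there are linear maps $\calR$, from
$H^1_{\rm loc}(\RR^d)$ to functions on $V$, and $\calI$, in the opposite
direction, with the following properties. If $J$ is either of them, the
values of $Jg$ on $U$ depend only on those of $g$ on $U'$, and
\begin{align}
\En_U(Jg)^{1/2}&\le(1+C/\ell)\,\En_{U'}(g)^{1/2},\label{eq:Ja}\\
\|Jg\|_U&\le\|g\|_{U'}+C\ell\,\En_{U'}(g)^{1/2},\label{eq:Jb}\\
\|g\|_U&\le\|Jg\|_{U'}+C\ell\,\En_{U'}(g)^{1/2}.\label{eq:Jc}
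\end{align}
The constant $C$ does not depend on $U$ or $\ell$.
\end{lemma}

\begin{proof}
Below, $v$ and $e$ range over fixed finite sets of representatives for the
orbits. Let $\widehat U$ be the union of the cubes $n+Q$ with
$\dist(n,U)<\ell/2$. It contains $U$. The translates $v+n$ and $e+n$ by
these $n$ include all vertices and edges lying in $U$, and they all lie in
$U'$. The function
\[
H(y)=\bigl(\ell^{-d}\En_{B(y,3\ell)}(g)\bigr)^{1/2}
\]
satisfies $\int_{\widehat U}H^2\le C\En_{U'}(g)$. Let $f$ be the discrete
member of the pair $g,Jg$, and $u$ the continuous one. Both (\ref{eq:Jb})
and (\ref{eq:Jc}) will follow, by the triangle inequality, from
\begin{equation}\label{eq:close}
\sum_{n+Q\subset\widehat U}\int_{n+Q}|f(v+n)-u(y)|^2\,dy
   \le C\ell^2\,\En_{U'}(g).
\end{equation}
Let $\eta(y)=\ell^{-d}\eta_1(y/\ell)$, where $\eta_1\ge0$ is a smooth
function of integral one supported in the unit ball.

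\smallskip
\emph{The map $\calR$.} The minimizer in (\ref{eq:A}) can be taken linear
in $\xi$. So there is a map $\hat x:V\to\RR^d$, with $\hat x-x$ periodic,
such that $A(\xi)=m^{-1}\sum_ew_e(\xi\cdot d\hat x(e))^2$. (This is the
harmonic realization of \cite{KS}.) Put $\tilde u=\eta*u$ and
$f=\calR u=\tilde u\circ\hat x$. On $B(y,\ell)$ we have
$|\nabla\tilde u|\le CH(y)$ and $|\nabla^2\tilde u|\le CH(y)/\ell$. Thus for
$y\in n+Q$,
\begin{align*}
f(v+n)&=\tilde u(y)+O(H(y)),\\
df(e+n)&=\nabla\tilde u(y)\cdot d\hat x(e)+O(H(y)/\ell).
\end{align*}
By Jensen's inequality $\int_{\widehat U}A(\nabla\tilde u)\le\En_{U'}(u)$
and $\int_{\widehat U}|\tilde u-u|^2\le C\ell^2\En_{U'}(u)$. Taking $L^2$
norms over $\widehat U$ gives (\ref{eq:Ja}) and (\ref{eq:close}).

\smallskip
\emph{The map $\calI$.} Let $\psi=1_Q*\eta$. Then $\int\psi=1$ and
$\sum_n\psi(y-n)=1$. The function
\[
u_v(y)=\sum_nf(v+n)\,\psi(y-x(v)-n)
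\]
depends only on the orbit of $v$. We fix a vertex $v_0$ and put
$u=\calI f=u_{v_0}$.

If $\mathbf e_i$ is a standard basis vector, then
$\partial_i\psi(y)=\psi_i(y)-\psi_i(y-\mathbf e_i)$, where $\psi_i$ is the
convolution of $\eta$ with Lebesgue measure on a facet of $Q$. Summation by
parts gives
\[
\partial_iu_v(y)=\sum_n\bigl(f(v+n)-f(v+n-\mathbf e_i)\bigr)\,
   \psi_i(y-x(v)-n).
\]
The differences here are sums of values of $\pm df$ along translates of a
fixed path. Hence $|\nabla u_v|\le CH(y)$ and
$|\nabla^2u_v|\le CH(y)/\ell$ on $B(y,\ell)$. For an edge $e$ from $v$ to
$v'$ let
\[
g_e(y)=\sum_ndf(e+n)\,\psi(y-x(v)-n)=u_{v'}(y+dx(e))-u_v(y).
\]
Then $|g_e|\le CH$ and $|\nabla g_e|\le CH/\ell$. Since $G$ is connected, it
follows that $u_v=u+O(H)$ and $\nabla u_v=\nabla u+O(H/\ell)$ for every $v$.
By Taylor's formula,
\[
g_e(y)=\nabla u(y)\cdot dx(e)+u_{v'}(y)-u_v(y)+O(H(y)/\ell).
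\]
Taking $\chi(v)=u_v(y)$ in (\ref{eq:A}), we obtain
\[
A(\nabla u(y))^{1/2}\le\Bigl(\frac1m\sum_ew_e\,g_e(y)^2\Bigr)^{1/2}
   +CH(y)/\ell .
\]
Now $g_e(y)^2\le\sum_ndf(e+n)^2\psi(y-x(v)-n)$ by Jensen's inequality, and
taking $L^2$ norms over $U$ gives (\ref{eq:Ja}).

Finally, for $y\in n+Q$,
\[
|f(v+n)-u_v(y)|^2\le C\ell^{-d}\sum_{|k|\le2\ell}|f(v+n)-f(v+n+k)|^2 .
\]
For fixed $k$, join $v$ to $v+k$ by a path of length $O(\ell)$ lying in
$B(0,3\ell)$. By Cauchy--Schwarz along its translates, the sum of the $k$-th
term over the relevant $n$ is at most $C\ell^2\En_{U'}(f)$. Since
$u_v=u+O(H)$, this proves (\ref{eq:close}).
\end{proof}

\begin{proposition}\label{prop:eigen}
Under the hypotheses of Theorem~\ref{th:main}, for all $k\le|V(NP)|$,
\[
\bigl|(1+\mu_k)^{-1/2}-(1+\lambda_k)^{-1/2}\bigr|\le CN^{-1/4}.
\]
\end{proposition}

\begin{proof}
Let $\Omega=NP$, with $N$ large. For functions on $\Omega$, and for
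functions on $V(NP)$, let $\|\cdot\|$ and $\En$ be the total norm and energy
of the problem under consideration, normalized as above. Put
$\|g\|_*^2=\|g\|^2+N^2\En(g)$. Each of the two numbers to be compared is the
maximum, over $k$-dimensional spaces, of the minimum of $\|g\|/\|g\|_*$. So
it is enough to find linear maps $J$, in both directions, with
\begin{equation}\label{eq:goal}
\|Jg\|_*\le(1+CN^{-1/4})\|g\|_*,\qquad
\|Jg\|\ge\|g\|-CN^{-1/4}\|g\|_* .
\end{equation}

The \emph{depth} of a point is its distance to the complement of $\Omega$.
For $\ell_0\le\ell\le\sqrt N$ let $\Omega^+=\Omega+B(0,20\ell)$, and let
$\Omega^-$ be the set of points of depth greater than $20\ell$. By
Lemma~\ref{lem:field}, if $C_2$ is a large constant, then
$\phi(y)=y+C_2\ell X(y/N)$ is a diffeomorphism of $\RR^d$ with
$\phi(\Omega^+)\subset\Omega^-$. It moves points by $O(\ell)$. Composition
with $\phi$ or $\phi^{-1}$ changes norms and energies by a factor
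$1+O(\ell/N)$. We take $\ell=\sqrt N$ unless we say otherwise, so that
$\ell\,\En(g)^{1/2}\le N^{-1/2}\|g\|_*$.

In the wired case extend all functions by zero, and put
\[
Jf=(\calI f)\circ\phi^{-1},\qquad Ju=\calR(u\circ\phi^{-1}).
\]
The first has compact support in $\Omega$, and the second is supported in
$V(NP)$. Lemma~\ref{lem:transfer} with $U=\RR^d$ gives (\ref{eq:goal}).

In the free case put
\[
Jf=(\calI f)\circ\phi\quad\text{on }\Omega,\qquad
Ju=\calR(u\circ\phi)\quad\text{on }V(NP).
\]
These make sense because $\calI f$ is defined on $\Omega^-$ and
$u\circ\phi$ is defined on $\Omega^+$. The first inequality in
(\ref{eq:goal}) follows from (\ref{eq:Ja}) and (\ref{eq:Jb}). By
(\ref{eq:Jc}), the second holds with $\|g\|$ replaced by the norm of $g$ on
the points of depth greater than $C_3\ell$, for a suitable constant $C_3$.
It remains to show that the norm of $g$ on the other points is
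$O(N^{-1/4})\|g\|_*$.

For a function on $\Omega$ this is (\ref{eq:layer}). For a function $f$ on
$V(NP)$, let $J_0f\in H^1(\Omega)$ be given by the construction above with
$\ell=\ell_0$. Then $\|J_0f\|_*\le C\|f\|_*$. Let $U$ be the set of points
with depth between $C_3\ell_0$ and $2C_3\sqrt N$. By (\ref{eq:Jc}) with
$\ell=\ell_0$, and by (\ref{eq:layer}) applied to $J_0f$,
\[
\|f\|_U\le CN^{-1/4}\|f\|_* .
\]
Since the rule is anchored, each vertex of $V(NP)$ of depth at most
$C_3\ell_0$ is joined to a vertex in $U$ by a path of bounded length in
$V(NP)$. Any vertex or edge is used by a bounded number of these paths. So
the norm of $f$ on the remaining vertices is at most
$C\|f\|_U+C\En(f)^{1/2}$, which finishes the proof.
\end{proof}

Let $\nu=\dim\ker\Delta$. Thus $\nu=0$ in the wired case and $\nu=1$ in the
free case. By the proposition, for large $N$ the kernel of $L_N$ also has
dimension $\nu$, and the other $\mu_k$ are bounded away from zero.

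\begin{proposition}\label{prop:long}
For large $N$ and all $s\ge N^{-1/(32d)}$,
\begin{equation}\label{eq:long}
|Z_N(sN^2)-Z(s)|\le CN^{-1/8}e^{-cs}.
\end{equation}
\end{proposition}

\begin{proof}
For $k\le N^{1/32}$ we have $(1+\lambda_k)^{1/2}\le CN^{1/32}$ by
(\ref{eq:weyl}). Proposition~\ref{prop:eigen} then gives
$|\mu_k-\lambda_k|\le CN^{-1/4+3/32}$. The zero eigenvalues cancel, and each
of the other $k$ in this range contributes at most $CN^{-5/32}se^{-cs}$. The
total is within the required bound.

For larger $k$, both $\mu_k$ and $\lambda_k$ are at least $cN^{1/(16d)}$, by
monotonicity. There are $O(N^d)$ such $\mu_k$, and the $\lambda_k$ obey
(\ref{eq:weyl}). So these terms contribute at most
$CN^d\exp(-csN^{1/(16d)})$, which is also within the bound.
\end{proof}

\section{Asymptotics}
\label{sec:5}

We first determine the behavior of the $\alpha_j$ at infinity. The small
time expansion of $Z$ comes out of the same argument.

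\begin{lemma}\label{lem:match}
There are constants $a_0,\dots,a_d$ such that
\begin{align}
\alpha_j(t)&=t^{-j/2}\bigl(a_j+O(t^{-1/16})\bigr)&&\text{as }t\to\infty,
   \label{eq:alpha}\\
Z(s)&=\sum_{j=0}^da_js^{-j/2}+O(s^{6d})&&\text{as }s\to0.\label{eq:Z}
\end{align}
\end{lemma}

\begin{proof}
Let $\beta_j(t)=t^{j/2}\alpha_j(t)$, $\delta=1/(200d)$ and $Y=t^\delta$,
with $t$ large. Suppose that $N$ is an integer for which $y=N/\sqrt t$
belongs to $[Y,4Y]$. Then $y^{-2}\ge N^{-1/(32d)}$, so (\ref{eq:long})
applies with $s=y^{-2}$. The right side of (\ref{eq:short}) is
$O(N^dy^{-2a})$, which is $O(1/t)$ if $a$ is large. Therefore
\begin{equation}\label{eq:overlap}
\Bigl|Z(y^{-2})-\sum_{j=0}^d\beta_j(t)y^j\Bigr|\le Ct^{-1/16}.
\end{equation}

So far $y$ is restricted to a grid of mesh $t^{-1/2}$. By (\ref{eq:weyl}),
on $[Y,4Y]$ the function $Z(y^{-2})$ is $O(Y^d)$ and its derivative is
$O(Y^{d-1})$. The polynomial is then $O(Y^d)$ on the grid, and by
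interpolation its derivative is also $O(Y^{d-1})$ on $[Y,4Y]$. Hence
(\ref{eq:overlap}) holds on the whole interval.

If $t\le t'\le2t$, the intervals belonging to $t$ and to $t'$ both contain
$[2Y,4Y]$. Subtracting, and interpolating once more, we find
\[
|\beta_j(t)-\beta_j(t')|\le Ct^{-1/16-j\delta}.
\]
Summing over dyadic intervals shows that $\beta_j(t)$ has a limit $a_j$, and
that $\beta_j(t)-a_j$ obeys the same bound. This gives (\ref{eq:alpha}).
Taking $y=Y$ and $s=Y^{-2}$ in (\ref{eq:overlap}) gives (\ref{eq:Z}),
because $t^{-1/16}=s^{1/(32\delta)}\le s^{6d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $s_0=N^{-1/(32d)}$ and $t_0=s_0N^2$, and let $\gamma$ be Euler's
constant. We have
\[
\Gamma(z)\zeta(z)=\int_0^\infty(Z(s)-\nu)\,s^{z-1}\,ds .
\]
Split the integral at $s_0$, and use (\ref{eq:Z}) together with
$1/\Gamma(z)=z+\gamma z^2+\cdots$. We see that $\zeta$ is regular at zero,
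that $\zeta(0)=a_0-\nu$, and that
\begin{multline}\label{eq:zetaprime}
\zeta'(0)=\zeta(0)(\log s_0+\gamma)-\sum_{j=1}^d\frac{2a_j}{j}s_0^{-j/2}\\
   +\int_{s_0}^\infty(Z(s)-\nu)\frac{ds}{s}+O(s_0^{6d}).
\end{multline}

On the discrete side, the identity
$\log\lambda=\int_0^\infty(e^{-t}-e^{-t\lambda})\,dt/t$ gives
\begin{equation}\label{eq:frullani}
\log\detp L_N=\int_0^\infty
   \bigl(Z_N(0)e^{-t}-Z_N(t)+\nu(1-e^{-t})\bigr)\frac{dt}{t}.
\end{equation}
By (\ref{eq:long}), the part of this integral with $t>t_0$ is
\begin{equation}\label{eq:tail}
-\int_{s_0}^\infty(Z(s)-\nu)\frac{ds}{s}+O(N^{-1/8}\log N).
\end{equation}
For $t<t_0$ we use (\ref{eq:short}), which is an equality at $t=0$. The
error after integration is $O(N^ds_0^a)$, and this is $O(1/N)$ for large
$a$. Define
\begin{align}
c_j&=\int_0^\infty\bigl(\alpha_j(0)e^{-t}-\alpha_j(t)\bigr)\frac{dt}{t},
   \qquad 1\le j\le d,\label{eq:cj}\\
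c_0&=\int_0^\infty
   \bigl(\alpha_0(0)e^{-t}-\alpha_0(t)+a_0(1-e^{-t})\bigr)\frac{dt}{t}.
   \label{eq:c0}
\end{align}
These integrals converge by Proposition~\ref{prop:short} and
(\ref{eq:alpha}), and (\ref{eq:alpha}) also evaluates their tails beyond
$t_0$. Since $\int_0^{t_0}(1-e^{-t})\,dt/t=\log t_0+\gamma+O(e^{-t_0})$, the
part of (\ref{eq:frullani}) with $t<t_0$ is
\begin{equation}\label{eq:head}
\sum_{j=0}^dc_jN^j+\sum_{j=1}^d\frac{2a_j}{j}s_0^{-j/2}
   -\zeta(0)(\log t_0+\gamma)+O\bigl(s_0^{-d/2}t_0^{-1/16}\bigr).
\end{equation}
Here $s_0^{-d/2}t_0^{-1/16}\le N^{1/64-63/512}\le N^{-1/10}$, and in
(\ref{eq:zetaprime}) $s_0^{6d}=N^{-3/16}$. Adding (\ref{eq:zetaprime}),
(\ref{eq:tail}) and (\ref{eq:head}), we obtain
\[
\log\detp L_N+\zeta'(0)=\sum_{j=0}^dc_jN^j-2\zeta(0)\log N+O(N^{-1/10}).
\]

It remains to distribute $c_0$ among the corners. Since
$a_0=\lim\alpha_0(t)$, the expression (\ref{eq:c0}) is linear in the
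function $\alpha_0$. By the last assertion of Proposition~\ref{prop:short},
$[P]\mapsto c_0$ is thus a well defined linear functional on the span of the
elements $[P]$, where $P$ runs over the polyhedra allowed in the theorem.
Extend it linearly to the span of all cones, and let $\kappa$ be its values
on the basis. Then $c_0=\sum_p\kappa(C_p)$.
\end{proof}

\section{The Izyurov--Khristoforov and Greenblatt results}
\label{sec:6}

For $d=2$ the constant $a_0$ in (\ref{eq:Z}) is the familiar corner term of
the heat trace. Under either boundary condition it equals
\[
a_0=\sum_p\frac{\pi^2-\theta_p^2}{24\pi\theta_p},
\]
where the interior angles $\theta_p$ are measured in linear coordinates in
which $A$ is Euclidean. With this value, (\ref{eq:main}) is the
Cardy--Peschel formula.

The closest earlier theorems are those of \cite{IK} and \cite{Gr}. Izyurov
and Khristoforov treat surfaces glued from squares or equilateral triangles,
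discretized by lattices with the corresponding reflection and rotation
symmetries. They allow cone points, flat bundles and mixed boundary
conditions, none of which are considered here. Greenblatt treats the wired
square lattice on polygons with arbitrary integer vertices. In the plane,
Theorem~\ref{th:main} adds arbitrary periodic graphs together with arbitrary
rational slopes, under both boundary conditions.

Like \cite{CJK} and \cite{IK}, we start from an integral of the heat trace.
In \cite{IK} the boundary terms are isolated by subtracting the heat kernels
of model half-planes and sectors, which are then analyzed one at a time.
Proposition~\ref{prop:poly} and Lemma~\ref{lem:match} take the place of that
analysis, and they are insensitive to the dimension. The cost is that
$c_1,\dots,c_{d-1}$ and $\kappa$ are not obtained in closed form. We have
made no attempt to optimize the exponent $1/10$.

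For the cubic lattice and a box in $\RR^d$, the heat trace is a product. One
finds $a_0=(-1/2)^d$ in the wired case and $a_0=2^{-d}$ in the free case.
These are the situations of \cite{HK} and \cite{Lo}. For instance, the
coefficient of $\log N$ in (\ref{eq:trees}) is then $2-d-2^{1-d}$.

Our result is also related to the Szeg\H{o} limit theorem, since the wired
Laplacian is a Toeplitz matrix whose symbol has an isolated zero. The idea
of computing traces by counting the translates of a path which fit in a
domain goes back to Kac \cite{Ka}. When the relevant kernels decay rapidly,
polynomial expansions with no logarithm were obtained for cubes by Dietlein
\cite{Di} and for polygons by Pfirsch \cite{Pf}. For the Fermi projection of
the massless Dirac operator, whose symbol is discontinuous at a point,
Bollmann \cite{Bo} found a logarithmic term on cubes for test polynomials of
degree at most three.

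\section{Spanning trees and convexity}
\label{sec:7}

The graph induced on $N\overline P$ need not be connected: near a sharp
edge, a whole row of vertices may be cut off from the rest. For a convex
polytope we show that nothing worse than this can happen.

\begin{proof}[Proof of Theorem~\ref{th:trees}]
Call $v$ \emph{$D$-deep} if $B(x(v),D)\subset NP$. Since $G$ is periodic and
connected, there is a $D_0$ such that any two vertices are joined by a path
lying at distance less than $D_0$ from the segment between them. By
convexity, all the $D_0$-deep vertices belong to one component of the
induced graph. For large $N$ this is the largest component, $\Gamma_N$.

Fix $D\ge D_0$, and consider only those $N$ which are large enough for
$D$-deep vertices to exist. We claim that every vertex of $\Gamma_N$ is
joined within $\Gamma_N$ to a $D$-deep vertex by a path whose length is
bounded independently of $N$. Write $\overline P$ as the set where
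$u_i\cdot y+b_i\ge0$ for all $i$, with $u_i$ and $b_i$ integral. To a pair
$(v,N)$ with $v\in\Gamma_N$ attach the vector with entries
\[
u_i\cdot x(v)+Nb_i\ \ge0 .
\]
Suppose that the vector of $(v+n,N')$ is entrywise at least that of $(v,N)$.
Then a path in $N\overline P$ from $v$ to a $D$-deep vertex translates to a
path in $N'\overline P$ from $v+n$ to a $D$-deep vertex. For $v$ in a fixed
orbit, the vectors lie in a fixed translate of the integer lattice. By
Dickson's lemma, which says that a set of non-negative integer vectors has
finitely many minimal elements, finitely many paths suffice. This proves the
claim.

Let $D'$ be a bound for these lengths when $D=D_0$. Let $V(S)$ consist of
the vertices which are joined, by a path lying in $\overline S$ with at most
$D'$ edges, to a vertex $v'$ with $B(x(v'),D_0)\subset S$. This is a rule.
For large $N$ the set $V(NP)$ is the vertex set of $\Gamma_N$, and by the
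claim the rule is anchored on $P$. The matrix-tree theorem gives
$\tau(\Gamma_N)=\detp L_N/|V(NP)|$, and
$|V(NP)|=m\Vol(P)N^d(1+O(1/N))$. So (\ref{eq:trees}) follows from
Theorem~\ref{th:main}, with a constant $c_0$ in place of the sum over
corners.

This constant is determined by the numbers $\tau(\Gamma_N)$, so it does not
depend on $D'$. Any finite family of convex polytopes can be handled with a
single $D'$, and hence with a single rule. Every linear relation among their
classes $[P]$ therefore holds among their constants $c_0$, and we obtain
$\kappa$ as at the end of \S\ref{sec:5}.
\end{proof}

Without convexity, a row of vertices can be cut off along its whole length
and yet be attached at its two ends. This changes the logarithmic term.

\begin{proposition}\label{prop:example}
There is a polyhedron $P\subset\RR^3$ such that the subgraph $\Gamma_N$ of
$\ZZ^3$ induced on $N\overline P$ is connected, and
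\[
\log\tau(\Gamma_N)=\sum_{j=1}^3c_jN^j-\bigl(2\zeta(0)+2\bigr)\log N+O(1).
\]
Thus convexity cannot be omitted from Theorem~\ref{th:trees}, nor anchoring
from Theorem~\ref{th:main}.
\end{proposition}

\begin{proof}
Let $K$ be the quadrilateral with vertices $(0,0)$, $(2,1)$, $(2,2)$ and
$(1,2)$. Take for $\overline P$ a column between two slabs,
\[
\overline P=\bigl(K\times[0,1]\bigr)\ \cup\
   \bigl([-1,3]^2\times([-1,0]\cup[1,2])\bigr).
\]
The origin has no neighbor in $NK\cap\ZZ^2$. The other points of this set
form a connected graph: by increasing the smaller coordinate one reaches the
diagonal, and the non-zero diagonal points are linked by a staircase.

Consider the rule which keeps the lattice points of $\overline S$ having at
least three neighbors in $\overline S$. On $NP$ it produces the graph
$\Gamma_N'$ obtained from $\Gamma_N$ by deleting the points $(0,0,k)$ with
$0<k<N$. This rule is anchored on $P$. In the slabs this is clear, and in the
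column one moves horizontally and applies to $K$ the claim in the preceding
proof. By Theorem~\ref{th:main}, $\log\tau(\Gamma_N')$ has an expansion of
the form (\ref{eq:trees}), with $d=3$.

Now $\Gamma_N$ is $\Gamma_N'$ together with a path of $N$ edges from
$(0,0,0)$ to $(0,0,N)$. A spanning tree of $\Gamma_N$ omits either one edge
of this path or none. By Kirchhoff's formula for the effective resistance,
\[
\tau(\Gamma_N)=(N+R_N)\,\tau(\Gamma_N'),
\]
where $R_N$ is the resistance in $\Gamma_N'$ between the two ends. They are
joined in $\Gamma_N'$ by a path of $N+4$ edges through the points $(1,1,k)$,
so $0\le R_N\le N+4$. Hence
$\log\tau(\Gamma_N)=\log\tau(\Gamma_N')+\log N+O(1)$.
\end{proof}

In higher dimensions the detached pieces may be sheets along faces of any
codimension greater than one. It would be interesting to describe their
contribution to the logarithmic and constant terms in general.

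\end{document}
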